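\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\li}{\langle}
\newcommand{\ri}{\rangle}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\wt}{\widetilde}

\title{\bf Bi-Lipschitz Embedding of Doubling Metric Spaces into Minkowski Space via Corrugations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which metric spaces embed bi-Lipschitzly into a finite-dimensional Minkowski space: they are exactly the doubling spaces. In Euclidean space the corresponding statement fails, even for subsets of Hilbert space, and Assouad's theorem has to replace the metric by a fractional power. We show that one negative coordinate removes this defect. For every $\theta>0$, a $K$-doubling space embeds into $\R^{N,1}$ with $N=O(\log K)$ and distortion $O\{(\log K)^{3+\theta}\}$, whatever its cardinality and aspect ratio. The main step is a convex integration scheme that realizes a power of the Euclidean distance with exponent greater than one, almost isometrically, inside $\R^{N,1}$. At this distortion the dimension is optimal up to a factor of order $\log\log K$. We also show that the distortion must grow with $K$ when the number of negative coordinates is fixed, and that it can be made arbitrarily close to one when more are allowed.
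\end{abstract}

\section{Introduction}

Objects that are known only through their pairwise distances are usually analyzed by placing them in a vector space of low dimension. Classical multidimensional scaling (MDS; Torgerson, 1952) does this by diagonalizing the double-centered matrix of squared distances. Unless the distances are Euclidean, that matrix has negative eigenvalues. One can discard them, or keep them as coordinates that enter the squared distance with a minus sign (Goldfarb, 1985; P\k{e}kalska and Duin, 2005). The second choice raises the question of how many coordinates of each sign are needed to reproduce all distances up to a bounded factor.

Let $\R^{p,q}$ be $\R^{p+q}$ with the quadratic form $Q(v)=\sum_{i\le p}v_i^2-\sum_{i>p}v_i^2$. The case $q=0$ is Euclidean space and the case $q=1$ is Minkowski space. A metric space $(X,d)$ \emph{embeds into $\R^{p,q}$ with distortion $D$} if some map $\phi:X\to\R^{p,q}$ satisfies
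\begin{equation}\label{eq:def}
d(x,y)^2\le Q\{\phi(x)-\phi(y)\}\le D^2d(x,y)^2\qquad\text{for all }x,y\in X.
\end{equation}
The space is \emph{$K$-doubling} if every closed ball of radius $2r$ is covered by $K$ closed balls of radius $r$. The bi-Lipschitz embedding problem asks for an intrinsic description of the spaces that satisfy \eqref{eq:def} for some $p$ and $D$. It is usually posed for $q=0$ (Semmes, 1996; Heinonen, 2003), where doubling is necessary but not sufficient. We study it for $q\ge1$:
\begin{quote}
\emph{Which metric spaces embed with finite distortion into a finite-dimensional space of indefinite signature? How many negative coordinates are required?}
\end{quote}

For Euclidean targets, Assouad (1983) proved that if $X$ is doubling then the snowflake $(X,d^{1-\eps})$ embeds for every $0<\eps<1$. Naor and Neiman (2012) made the dimension independent of $\eps$; see Tao (2021), Naor and Ren (2026) and Ryoo (2026) for later work on the dependence on the parameters. The snowflake cannot be removed. The Heisenberg group (Pansu, 1989; Semmes, 1996) and the spaces of Laakso (2002) are doubling and do not embed even into Hilbert space. Lang and Plaut (2001) asked whether doubling subsets of Hilbert space embed in finite dimension, and the answer was recently shown to be negative (OpenAI, 2026).

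Less is known for indefinite targets. Minemyer (2021) embedded every proper $n$-dimensional length space into $\R^{3n+6,1}$ so that energy is preserved along a countable family of geodesics. That result does not give \eqref{eq:def} for all pairs. Muravya, Bespalov and Vozianova (2026) controlled all pairs of a finite metric space and found thresholds at which the worst-case dimension changes. Those dimensions grow with the number of points, and the number of negative coordinates is unrestricted.

We show that one negative coordinate is enough for every doubling space. The idea is to undo the snowflake after applying Assouad's theorem. A zigzag in a timelike direction makes a spacelike segment shorter. By adding such corrugations at finer and finer scales, in all directions in turn, we obtain a copy of $\R^N$ in $\R^{N,1}$ on which distances behave like $|x-y|^{1+\eps}$.

The paper makes three contributions.

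\medskip
\noindent{\bf 1. Solution of the embedding problem in indefinite signature.} For each fixed $q\ge1$, a metric space embeds into some $\R^{p,q}$ if and only if it is doubling (Corollary~\ref{cor:main}). A $K$-doubling space needs only $O(\log K)$ positive coordinates and one negative coordinate, with distortion polylogarithmic in $K$ (Theorem~\ref{thm:doubling}).

\medskip
\noindent{\bf 2. Powers of the Euclidean distance with exponent above one.} We embed $(\R^N,|x-y|^{1+\eps})$ into $\R^{N,1}$ with distortion arbitrarily close to one, for all $\eps$ below an explicit threshold (Theorem~\ref{thm:power}).

\medskip
\noindent{\bf 3. Trade-off between distortion and signature.} With $q\ge1$ negative coordinates, some $K$-doubling spaces require $qD\ge c\log K/\log\log K$, however large $p$ is (Theorem~\ref{thm:lower}). If $q$ may depend on $K$ and on the accuracy, any distortion above one is attainable (Theorem~\ref{thm:almost}).

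\medskip
\noindent{\bf Relation to existing work.} Corrugations go back to Nash (1954) and Kuiper (1955), and their use in indefinite signature to Gromov (1986, Section~2.4.9). We smooth before each corrugation, as Conti, De Lellis and Sz\'ekelyhidi (2012) do before each stage. These constructions converge to a prescribed metric in the $C^1$ topology. Here the induced metrics tend to zero at a prescribed rate, the tangent planes undergo unbounded Lorentz boosts, and chords of every length must be controlled. Theorem~\ref{thm:power} is a counterpart for exponents above one of the quasi-helices of Kahane (1981). Theorem~\ref{thm:lower} adapts the expander arguments of Linial, London and Rabinovich (1995) and Bartal, Linial, Mendel and Naor (2005). Theorem~\ref{thm:almost} uses Assouad's coloring of nets, which Har-Peled and Mendel (2006) also used for almost isometric snowflake embeddings into $\ell_\infty^m$.

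Section~\ref{sec:method} describes the construction, Section~\ref{sec:theory} states the results, and Section~\ref{sec:conclusion} lists the questions that remain. The appendix contains the proofs.

\medskip
\noindent{\bf Notation.} We write $\li\cdot,\cdot\ri$ for the bilinear form of $Q$, $u^\top v$ for the Euclidean inner product, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the operator norm of a linear or multilinear map. Let $[M]=\{1,\ldots,M\}$. The letters $c$ and $C$ denote positive absolute constants whose values may differ between occurrences.

\section{Indefinite Representations and Timelike Corrugations}\label{sec:method}

\subsection{Double centering and signature}

Let $\Delta$ be a symmetric real kernel on a set $X$ that vanishes on the diagonal. On the finitely supported functions $\mu:X\to\R$ with $\sum_x\mu(x)=0$, define the quadratic form
\[
B_\Delta(\mu)=-\frac12\sum_{x,y}\mu(x)\mu(y)\Delta(x,y).
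\]
For finite $X$, this is the form of the double-centered matrix in MDS. The following lemma is classical. It lets us pass to limits of kernels instead of maps, which is convenient because the Lorentz group is not compact.

\begin{lemma}\label{lem:mds}
There is a map $\phi:X\to\R^{p,q}$ with $\Delta(x,y)=Q\{\phi(x)-\phi(y)\}$ if and only if $B_\Delta$ has no positive definite subspace of dimension $p+1$ and no negative definite subspace of dimension $q+1$. This property is preserved under pointwise limits of kernels.
\end{lemma}

\subsection{Spacelike maps and rank-one coordinates}

Fix $N\ge1$ and identify $\R^N$ with $V=\{x\in\R^{N+1}:\ones^\top x=0\}$. List the $M=N(N+1)/2$ unit vectors $(e_i-e_j)/\sqrt2$, $i<j$, as $\xi_1,\ldots,\xi_M$. Extend a symmetric operator $h$ on $V$ to $\R^{N+1}$ by setting $h\ones=0$. It then has the unique expansion
\begin{equation}\label{eq:coordinates}
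h=\sum_{k=1}^Mc_k(h)\,\xi_k\xi_k^\top,\qquad |c_k(h)|\le2\|h\|,\qquad c_k(I)=\omega:=\frac2{N+1},
\end{equation}
where $c_k(h)=-2h_{ij}$ for $\xi_k=(e_i-e_j)/\sqrt2$.

Let $J$ be the matrix of $Q$ on $\R^{N,1}$ and $e_0$ its last basis vector, so that $Q(e_0)=-1$. A linear map $P:V\to\R^{N,1}$ is \emph{spacelike} if $g(P)=P^\top JP$ is positive definite. Its range then has a unique normal $\nu=\nu(P)$ with $Q(\nu)=-1$ and $\li\nu,e_0\ri<0$. This normal defines a Euclidean norm
\[
|v|_\nu^2=Q(v)+2\li v,\nu\ri^2,\qquad\text{which satisfies}\qquad |\li v,w\ri|\le|v|_\nu|w|_\nu.
\]
We write $\|\cdot\|_\nu$ for the associated operator norms. For a map $\Psi:V\to\R^{N,1}$ with spacelike derivative, let $g(x)=g\{D\Psi(x)\}$ and $\nu(x)=\nu\{D\Psi(x)\}$. Errors will always be measured in the norm given by the current normal.

\subsection{The corrugation profile}

Let $0<\beta\le\beta_0$ and put
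\[
\kappa=c_*\beta^2,\qquad\lambda=1-\kappa,\qquad\eta=\frac{\kappa\omega}{8M},
\]
where $\beta_0$ and $c_*$ are small absolute constants. Fix $k\in[M]$ and write $\xi=\xi_k$. We want to change a spacelike $P$ so that $c_k\{g(P)\}$ becomes $\lambda\omega$ and the other coefficients stay fixed. With $g=g(P)$, set
\begin{equation}\label{eq:frame}
\gamma=\xi^\top g^{-1}\xi,\qquad\zeta=\frac{Pg^{-1}\xi}{\sqrt\gamma},\qquad s=\gamma\{c_k(g)-\lambda\omega\},\qquad b=\sqrt{s(2-s)},
\end{equation}
and suppose that $0<s<1$. Since $\sqrt{1-b^2}=1-s$, both of the functions
\[
\ell_+(\tau)=1+b\cos\tau,\qquad\ell_-(\tau)=\frac{1-s}{1+b\cos\tau}
\]
have mean one over a period. Hence the profile
\begin{equation}\label{eq:profile}
W(P,\tau)=\frac1{2\sqrt\gamma}\int_0^\tau\bigl[\{\ell_+(t)-1\}(\zeta+\nu)+\{\ell_-(t)-1\}(\zeta-\nu)\bigr]\,dt
\end{equation}
is $2\pi$-periodic in $\tau$. We have $P^\top J\zeta=\xi/\sqrt\gamma$, $P^\top J\nu=0$, $Q(\zeta)=1$ and $\li\zeta,\nu\ri=0$. Expanding the square therefore gives
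\begin{equation}\label{eq:exact}
g\bigl(P+\partial_\tau W\,\xi^\top\bigr)=g+\frac{\ell_+\ell_--1}{\gamma}\,\xi\xi^\top=g-\{c_k(g)-\lambda\omega\}\,\xi\xi^\top,
\end{equation}
which is the required change. Moreover, $W(LP,\tau)=LW(P,\tau)$ for every Lorentz transformation $L$ that preserves the time orientation.

\subsection{One corrugation step}

Given $\Psi$ and a frequency $A$, let $\wt\Psi(x)$ be the average of $\Psi$ over the ball of radius $A^{-1/2}$ centered at $x$, and define
\begin{equation}\label{eq:step}
\Psi'(x)=\wt\Psi(x)+A^{-1}W\bigl\{D\wt\Psi(x),A\xi^\top x\bigr\}.
\end{equation}
The averaging restores the derivative that is lost by evaluating $W$ at $D\wt\Psi$. The amplitude $b$ depends on the current metric, so the step also erases any earlier error in the $k$th coefficient. Write $g'$ and $\nu'$ for the metric and normal of $\Psi'$.

\begin{proposition}\label{prop:step}
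There is an absolute constant $C_*$ with the following property. Let $A\ge(N/\beta)^{C_*}$, and let $\Psi:V\to\R^{N,1}$ be a $C^2$ map that satisfies, at every point,
\begin{equation}\label{eq:hyp}
\|g-I\|\le2\kappa,\qquad|c_k(g)-\omega|\le\kappa\omega/4,\qquad\|D^2\Psi\|_\nu\le\beta.
\end{equation}
Then $\Psi'$ is a $C^2$ map with spacelike derivative, and at every point:
\begin{enumerate}
\item[(i)] $|c_k(g')-\lambda\omega|\le\eta$, and $|c_l(g')-c_l(g)|\le\eta$ for $l\ne k$;
\item[(ii)] $\|D^2\Psi'\|_{\nu'}\le\beta A/2$;
\item[(iii)] $|\Psi'-\Psi|_\nu\le2\beta/A$, and the norms $|\cdot|_\nu$ and $|\cdot|_{\nu'}$ agree within a factor of two.
\end{enumerate}
\end{proposition}

After rescaling by $A$, conclusion (ii) returns the last hypothesis in \eqref{eq:hyp}. The step can therefore be repeated indefinitely with the same frequency ratio. One pass through the $M$ directions multiplies the metric by about $\lambda$ and the length scale by $A^{-M}$, and this produces a power law.

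\section{Embedding Guarantees and Lower Bounds}\label{sec:theory}

\subsection{Powers of the Euclidean distance}

\begin{theorem}\label{thm:power}
Let $N\ge1$, $0<\delta<1$ and $0<\eps\le c\delta^2/\{N^2\log(2N/\delta)\}$, for a sufficiently small absolute constant $c$. There is a map $F:\R^N\to\R^{N,1}$ such that
\[
|x-y|^{2+2\eps}\le Q\{F(x)-F(y)\}\le(1+\delta)^2|x-y|^{2+2\eps}\qquad\text{for all }x,y\in\R^N.
\]
\end{theorem}

No such map exists into a normed space, since the triangle inequality along a finely divided segment would make it constant. The theorem relies on the failure of the triangle inequality for spacelike vectors.

\subsection{Doubling spaces in Minkowski space}

We combine Theorem~\ref{thm:power} with Theorem~1.2 of Naor and Neiman (2012). It states that for $K\ge2$, $0<\eps'<1/2$ and $0<\theta<1$, every $K$-doubling space admits a map $f:X\to\R^N$ with
\begin{equation}\label{eq:nn}
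d(x,y)^{1-\eps'}\le|f(x)-f(y)|\le D_0\,d(x,y)^{1-\eps'},\quad N\le\frac{C\log K}{\theta},\quad D_0\le C\Bigl(\frac{\log K}{\eps'}\Bigr)^{1+\theta}.
\end{equation}
The bound on $N$ does not involve $\eps'$. This matters because Theorem~\ref{thm:power} forces $\eps'$ to be small in terms of $N$.

\begin{theorem}\label{thm:doubling}
For every $\theta>0$ there is a constant $C_\theta$ such that every $K$-doubling metric space, $K\ge2$, embeds into $\R^{N,1}$ with
\[
N\le C_\theta\log K\qquad\text{and}\qquad D\le C_\theta(\log K)^{3+\theta}.
\]
\end{theorem}

The next result is the converse. It holds in every signature.

\begin{theorem}\label{thm:converse}
A metric space that embeds into $\R^{p,q}$ with distortion $D$ is $(33D^2)^{p+q+2}$-doubling.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $q\ge1$. A metric space embeds with finite distortion into $\R^{p,q}$ for some finite $p$ if and only if it is doubling.
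\end{corollary}

Thus the Heisenberg group, the Laakso spaces and all doubling subsets of Hilbert space embed into Minkowski space. The counterexamples cited in the introduction show that $q\ge1$ cannot be weakened. For these spaces $\phi$ is not Lipschitz for the Euclidean norm, since otherwise its positive coordinates would form a Euclidean embedding.

In terms of MDS, Theorem~\ref{thm:doubling} says that the distances of an $n$-point $K$-doubling space can be changed by a factor $(\log K)^{O(1)}$ so that the double-centered matrix has rank $O(\log K)$ and at most one negative eigenvalue. With no negative eigenvalue, a factor of order $\sqrt{\log n}$ can be necessary at bounded $K$, whatever the rank (Gupta, Krauthgamer and Lee, 2003). Applied to $K$ equidistant points, Theorem~\ref{thm:converse} shows that polylogarithmic distortion requires dimension at least of order $\log K/\log\log K$.

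\subsection{Distortion and the number of negative coordinates}

With a fixed number of negative coordinates, the distortion must grow with $K$.

\begin{theorem}\label{thm:lower}
For infinitely many $K$ there is a $K$-doubling space such that every embedding of it into $\R^{p,q}$, with $q\ge1$ and $p$ arbitrary, has distortion $D$ satisfying $qD\ge c\log K/\log\log K$.
\end{theorem}

With enough negative coordinates, the distortion can instead be made as small as desired.

\begin{theorem}\label{thm:almost}
For every $K\ge2$ and $\eps>0$ there is $m=m(K,\eps)$ such that every $K$-doubling space embeds into $\R^{m,m}$ with distortion $1+\eps$.
\end{theorem}

Theorem~\ref{thm:almost} is much easier than Theorem~\ref{thm:doubling}. It follows by squaring a finite-rank approximation of $d$, an operation that gives no useful control on the number of negative eigenvalues.

\section{Conclusion}\label{sec:conclusion}

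Doubling is the only obstruction to a bi-Lipschitz embedding as soon as the target has one negative coordinate. That coordinate can be reused at every scale and in every direction to cancel the stretching that Assouad's construction accumulates.

Some questions remain open. Our results do not characterize the spaces that embed into Euclidean space. For $q=1$, they place the optimal distortion between $\log K/\log\log K$ and $(\log K)^{3+o(1)}$, and we have not determined the exponent. We also do not know whether doubling subsets of Hilbert space embed into Minkowski space with distortion arbitrarily close to one.

\appendix

\section{Proof of Lemma~\ref{lem:mds}}

If $\phi$ exists, then $B_\Delta(\mu)=Q\{\sum_x\mu(x)\phi(x)\}$, which gives the condition.

Conversely, assume the condition and divide the domain of $B_\Delta$ by its radical. Suppose the quotient contained $p+q+1$ independent vectors. Their pairings with the quotient would be independent linear functionals, so some finite Gram matrix of $B_\Delta$ would have rank at least $p+q+1$. It would then have $p+1$ positive or $q+1$ negative eigenvalues, which is excluded. Hence the quotient is finite-dimensional, and by Sylvester's law it is isometric to a subspace of $\R^{p,q}$. Fix $x_0$ and let $\phi(x)$ be the class of $\delta_x-\delta_{x_0}$. Then $Q\{\phi(x)-\phi(y)\}=B_\Delta(\delta_x-\delta_y)=\Delta(x,y)$.

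Definiteness on a fixed finite-dimensional subspace is an open condition on finitely many values of $\Delta$. This proves the last assertion. \qed

\section{Proof of Proposition~\ref{prop:step}}

\noindent{\bf Step 1: bounds independent of the dimension.} Let $E:V\to e_0^\perp$ be a linear isometry. For complex linear maps $P$ near $E$, define $g,\gamma,\zeta$ by the formulas above, with transposes taken without conjugation, and set
\[
\nu(P)=\frac{\wt\nu}{\sqrt{-Q(\wt\nu)}},\qquad\wt\nu=e_0-Pg^{-1}P^\top Je_0.
\]
For real $P$ this is the normal defined earlier. By the Neumann series, there is an absolute $\rho_0>0$ such that $g^{-1},\gamma,\zeta,\nu$ are holomorphic on $\|P-E\|\le\rho_0$ and differ from their values $I,1,E\xi,e_0$ at $E$ by at most $C\|P-E\|$. Decrease $\rho_0$ so that $|\gamma-1|\le1/10$ on this ball and so that
\begin{equation}\label{eq:norms}
\tfrac12|v|\le|v|_{\nu(P)}\le2|v|\qquad\text{for real $P$ with }\|P-E\|\le\rho_0.
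\end{equation}

Let $P_0$ be real, with $\|P_0-E\|\le\rho_0/2$ and $|c_k\{g(P_0)\}-\omega|\le\kappa\omega/2$. Put $\rho=c\kappa\omega$ with $c$ small. On the complex ball $\|P-P_0\|\le\rho$, the number $c_k(g)-\lambda\omega$ lies within $3\kappa\omega/4$ of $\kappa\omega$, by \eqref{eq:coordinates}. Hence $s(2-s)$ has positive real part and $|s|\le2\kappa$. So $b$ is holomorphic on this ball, with $|b|\le C\sqrt\kappa$. By \eqref{eq:profile}, for $0\le\tau\le2\pi$,
\begin{equation}\label{eq:W}
|W|+|\partial_\tau W|+|\partial_\tau^2W|\le C\sqrt\kappa\le\beta/20,
\end{equation}
where the last inequality fixes $c_*$. Cauchy's estimates give, at $P_0$,
\begin{equation}\label{eq:cauchy}
\|D_PW\|+\|D_P\partial_\tau W\|\le C/\rho,\qquad\|D_P^2W\|\le C/\rho^2.
\end{equation}
By periodicity, \eqref{eq:W} and \eqref{eq:cauchy} hold at $P_0$ for all real $\tau$.

\medskip
\noindent{\bf Step 2: a local frame.} Fix $x$. The construction commutes with Lorentz transformations that preserve the time orientation, so we may assume $\nu(x)=e_0$. Then $|\cdot|_{\nu(x)}=|\cdot|$ and $D\Psi(x)=Eg(x)^{1/2}$ for an isometry $E$ as above. In particular, $\|D\Psi(x)-E\|\le2\kappa$.

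Move from $x$ along a segment of length at most one. As long as $\|D\Psi-E\|\le\rho_0$, conditions \eqref{eq:hyp} and \eqref{eq:norms} give $\|D^2\Psi\|\le2\beta$, and hence $\|D\Psi-E\|\le2\kappa+2\beta$. This is less than $\rho_0/4$ if $\beta_0$ is small. By continuity the bound holds along the whole segment. Thus, for $|y-x|\le1$,
\begin{equation}\label{eq:local}
\|D^2\Psi(y)\|_{\nu(x)}\le2\beta,\qquad\tfrac12|v|_{\nu(x)}\le|v|_{\nu(y)}\le2|v|_{\nu(x)}.
\end{equation}

\medskip
\noindent{\bf Step 3: smoothing.} The average of a continuous function over a moving ball of radius $r$ is $C^1$. Its derivative is a surface integral, bounded by $N/r$ times the supremum of the function on the ball. Hence $\wt\Psi$ is $C^3$, and \eqref{eq:local} gives, at $x$,
\begin{equation}\label{eq:smooth}
\begin{aligned}
|\wt\Psi-\Psi|&\le\beta/A,&\qquad\|D\wt\Psi-D\Psi\|&\le2\beta A^{-1/2},\\
\|D^2\wt\Psi\|&\le2\beta,&\|D^3\wt\Psi\|&\le2\beta NA^{1/2}.
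\end{aligned}
\end{equation}
The first bound uses that the linear Taylor term has mean zero on the ball.

The quantities $1/\rho$ and $1/\eta$ are bounded by fixed powers of $N/\beta$. So each requirement below that $A$ be large holds once $C_*$ is large enough. Put $P_0=D\wt\Psi(x)$. Then $\|g(P_0)-g(x)\|\le CA^{-1/2}$, so $P_0$ satisfies the assumptions of Step~1. Since $x$ was arbitrary, $\Psi'$ is well defined and $C^2$.

\medskip
\noindent{\bf Step 4: the conclusions.} Differentiating \eqref{eq:step} and using \eqref{eq:cauchy} and \eqref{eq:smooth}, we obtain
\[
D\Psi'(x)=P_0+\partial_\tau W\,\xi^\top+R,\qquad\|R\|\le C/(\rho A).
\]
By \eqref{eq:exact}, the metric of $P_0+\partial_\tau W\,\xi^\top$ has $k$th coefficient $\lambda\omega$, and its other coefficients are those of $g(P_0)$. The errors in (i) are therefore at most $C\{A^{-1/2}+(\rho A)^{-1}\}\le\eta$.

Next, $\|D\Psi'(x)-E\|\le\beta\le\rho_0$. So $D\Psi'(x)$ is spacelike, and \eqref{eq:norms} compares $|\cdot|_{\nu'}$ with $|\cdot|_\nu$. Also $|\Psi'-\Psi|\le\beta/A+\beta/(20A)$. This proves (iii).

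Differentiating once more gives
\begin{align*}
\|D^2\Psi'(x)\|
&\le\|D^2\wt\Psi\|+A|\partial_\tau^2W|+2\|D_P\partial_\tau W\|\,\|D^2\wt\Psi\|\\
&\qquad+A^{-1}\bigl(\|D_P^2W\|\,\|D^2\wt\Psi\|^2+\|D_PW\|\,\|D^3\wt\Psi\|\bigr)\\
&\le\frac{\beta A}{20}+C\Bigl(\frac1\rho+\frac1{\rho^2A}+\frac N{\rho A^{1/2}}\Bigr)\le\frac{\beta A}4.
\end{align*}
Passing to the norm $|\cdot|_{\nu'}$ costs a factor of two, which proves (ii). \qed

\section{Proofs of Theorems~\ref{thm:power} and~\ref{thm:doubling}}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Let $\beta$ be a small absolute multiple of $\delta$, and define $A$ by $A^{-2\eps M}=\lambda$. Then $\log A\ge\kappa/(2\eps M)$, so the assumption on $\eps$ ensures $A\ge(N/\beta)^{C_*}$ and $A\ge4$.

\medskip
\noindent{\bf Step 1: iteration.} Write each integer $j\ge0$ as $j=aM+k-1$ with $a\ge0$ and $k\in[M]$, and put
\[
r_j=A^{-j},\qquad\sigma_j=\lambda^{a/2}.
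\]
Let $\Psi_0:V\to e_0^\perp$ be a linear isometry. Given $\Psi_j$, apply Proposition~\ref{prop:step} in direction $\xi_k$ to the map $x\mapsto\Psi_j(r_jx)/(\sigma_jr_j)$. Undo this rescaling to obtain $\Psi_{j+1}$. Let $g_j$ and $\nu_j$ be the metric and normal of $\Psi_j$. We claim that, at every point,
\begin{equation}\label{eq:invariant}
\|D^2\Psi_j\|_{\nu_j}\le\frac{\beta\sigma_j}{r_j},\qquad
\Bigl|\frac{c_l(g_j)}{\sigma_j^2}-\omega_l\Bigr|\le\frac{\kappa\omega}4,\qquad
\omega_l=\begin{cases}\lambda\omega,&l<k,\\ \omega,&l\ge k.\end{cases}
\end{equation}
By \eqref{eq:coordinates}, the bounds on the coefficients imply
\[
(1-5\kappa/4)I\preceq g_j/\sigma_j^2\preceq(1+\kappa/4)I.
\]
So \eqref{eq:invariant} gives all the hypotheses \eqref{eq:hyp} for the next step.

The claim holds for $j=0$. Suppose it holds at all earlier indices. The first bound follows from Proposition~\ref{prop:step}(ii), since $\sigma_j\ge\sigma_{j-1}/2$. For the second, consider the last step that used direction $\xi_l$. It occurred among the preceding $M$ steps, and its target value was $\omega_l\sigma_j^2$. If there was no such step, the initial value equals $\omega_l\sigma_j^2$ and fewer than $M$ steps have been made. By Proposition~\ref{prop:step}(i), each of these at most $M$ steps contributes an error of at most $\eta\sigma_j^2/\lambda\le2\eta\sigma_j^2$. Since $2M\eta=\kappa\omega/4$, the claim follows.

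\medskip
\noindent{\bf Step 2: chords.} Fix $n>j$ and points with $r_{j+1}\le|x-y|\le r_j$. We measure all vectors in the norm $|\cdot|_{\nu_j(x)}$. Put $v=D\Psi_j(x)(y-x)$. By \eqref{eq:local}, after rescaling, and Taylor's theorem,
\[
|\Psi_j(y)-\Psi_j(x)-v|_{\nu_j(x)}\le\beta\sigma_j|x-y|.
\]
For $z\in\{x,y\}$ and $i\ge j$, Proposition~\ref{prop:step}(iii) and \eqref{eq:local} give
\[
|\Psi_{i+1}(z)-\Psi_i(z)|_{\nu_i(z)}\le2\beta\sigma_ir_{i+1},\qquad|\cdot|_{\nu_j(x)}\le2^{i-j+1}|\cdot|_{\nu_i(z)}.
\]
Summing over $i$ yields
\[
|\Psi_n(z)-\Psi_j(z)|_{\nu_j(x)}\le4\beta\sigma_jr_{j+1}\sum_{t\ge0}(2/A)^t\le8\beta\sigma_j|x-y|.
\]
Hence $\Psi_n(y)-\Psi_n(x)=v+w$ with $|w|_{\nu_j(x)}\le17\beta\sigma_j|x-y|$.

The vector $v$ is orthogonal to $\nu_j(x)$, so $|v|_{\nu_j(x)}^2=Q(v)$. This lies within a factor $1\pm2\kappa$ of $\sigma_j^2|x-y|^2$. Since $|Q(v+w)-Q(v)|\le2|v|_{\nu_j(x)}|w|_{\nu_j(x)}+|w|_{\nu_j(x)}^2$, the same holds for $Q(v+w)$ with a factor $1\pm C\beta$. By the choice of $A$,
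\[
\lambda\sigma_j^2\le\lambda^{(j+1)/M}\le|x-y|^{2\eps}\le\lambda^{j/M}\le\sigma_j^2.
\]
We conclude that
\begin{equation}\label{eq:chord}
\Bigl|\frac{Q\{\Psi_n(x)-\Psi_n(y)\}}{|x-y|^{2+2\eps}}-1\Bigr|\le C\beta\qquad\text{whenever }r_n\le|x-y|\le1.
\end{equation}

\medskip
\noindent{\bf Step 3: passage to the limit.} Put $R_n=r_n^{-1/2}$ and $F_n(x)=R_n^{1+\eps}\Psi_n(x/R_n)$. Then $F_n$ satisfies the inequality in \eqref{eq:chord} for $R_n^{-1}\le|x-y|\le R_n$. Take the pointwise limit of the kernels $Q\{F_n(x)-F_n(y)\}$ along a free ultrafilter. By Lemma~\ref{lem:mds}, the limit is realized by a map $F:V\to\R^{N,1}$, and it satisfies the same inequality for all $x\ne y$. Multiply $F$ by $(1-C\beta)^{-1/2}$. This proves the theorem if $\beta/\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
We may assume $\theta<1$. Let $N=\lceil4C\log K/\theta\rceil$, where $C\ge1$ is the constant in \eqref{eq:nn}. Let $\eps=c/\{N^2\log(4N)\}$ be admissible in Theorem~\ref{thm:power} with $\delta=1/2$, and put $\eps'=\eps/(1+\eps)$. Take $f:X\to\R^N$ from \eqref{eq:nn}, with $\theta/4$ in place of $\theta$, and take $F$ from Theorem~\ref{thm:power}.

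Since $(1-\eps')(1+\eps)=1$, the map $F\circ f$ satisfies \eqref{eq:def} with $D=\frac32D_0^{1+\eps}$. Here
\[
D_0\le C\{N^3\log(4N)\}^{1+\theta/4}\le C_\theta(\log K)^{3+\theta}.
\]
The first bound also gives $\eps\log D_0\le C$, so $D\le CD_0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:converse}--\ref{thm:almost}}

\begin{proof}[Proof of Theorem~\ref{thm:converse} and Corollary~\ref{cor:main}]
Let $S$ be a finite subset of a ball of radius $2r$, with mutual distances greater than $r$. For $x\in S$, define $f_x(z)=Q\{\phi(x)-\phi(z)\}$ on $S$. These functions lie in the span of the constant function, $Q\circ\phi$ and the coordinates of $\phi$. That span has dimension at most $p+q+2$.

In the supremum norm, $\|f_x\|_\infty\le16D^2r^2$. For $x\ne y$, we have $\|f_x-f_y\|_\infty\ge f_x(y)-f_y(y)>r^2$. Comparing the volumes of the balls of radius $r^2/2$ around the $f_x$ gives $|S|\le(1+32D^2)^{p+q+2}$. The balls of radius $r$ around a maximal such $S$ cover the original ball, which proves the theorem. The corollary follows from Theorems~\ref{thm:doubling} and~\ref{thm:converse}, since $\R^{N,1}\subset\R^{N,q}$.
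\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For arbitrarily large $n$ there is an $18$-regular graph on $n$ vertices whose random walk matrix $T$ satisfies $\|T-\ones\ones^\top/n\|\le1/2$ (Lubotzky, Phillips and Sarnak, 1988). Its path metric $d$ is trivially $n$-doubling. Its diameter is at most $\log_2n+1$, because $T^s$ has positive entries when $2^s>n$. Let $\phi$ satisfy \eqref{eq:def}, and put $\Lambda=D(\log_2n+1)$.

We first find a large subset on which the negative coordinates hardly vary. The double-centered matrix of $\Delta(x,y)=Q\{\phi(x)-\phi(y)\}$ has at most $q$ negative eigenvalues, and its norm is at most $n\Lambda^2/2$. Its spectral decomposition gives Euclidean vectors $a_x$ and $t_x\in\R^q$ with
\[
\Delta(x,y)=|a_x-a_y|^2-|t_x-t_y|^2,\qquad\sum_x|t_x|^2\le qn\Lambda^2/2.
\]
At least half of the $t_x$ lie in the ball of radius $\sqrt q\Lambda$. Covering that ball by balls of radius $1/2$, we find a set $S$ of density $\alpha=|S|/n\ge\frac12(5\sqrt q\Lambda)^{-q}$ on which $|t_x-t_y|\le1$. Thus
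\[
d(x,y)^2\le|a_x-a_y|^2\le2D^2d(x,y)^2\qquad\text{for }x,y\in S.
\]
After a translation, $|a_x|^2\le2\Lambda^2$ on $S$.

Let $s=\lceil\log_2(8\Lambda^2/\alpha)\rceil\le Cq\log(q\Lambda)$ and $R=T^s-\ones\ones^\top/n$, so that $\|R\|\le2^{-s}$. Then $\sum_{x,y\in S}T^s_{xy}\le2\alpha^2n$. Expanding the square also gives
\[
\Bigl|\sum_{x,y\in S}R_{xy}|a_x-a_y|^2\Bigr|\le8\cdot2^{-s}|S|\Lambda^2\le\alpha^2n.
\]
Since $T^s_{xy}>0$ implies $d(x,y)\le s$, it follows that
\[
\frac1{|S|^2}\sum_{x,y\in S}d(x,y)^2\le4D^2s^2+1.
\]

If $|S|\ge\sqrt n$, the left side is at least $c\log^2n$, because the degree is bounded. If $|S|<\sqrt n$, then $s\ge\frac12\log_2n$. In both cases $qD\log(q\Lambda)\ge c\log n$. Finally, either $qD\ge\log n$ or $\log(q\Lambda)\le C\log\log n$. This proves the theorem with $K=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
Fix $0<t<1/2$, and in this proof let $r_j=(1+t)^j$ for $j\in\mathbb Z$. Let $Z_j$ be a maximal $(tr_j/8)$-separated set. Normalize the functions $\{tr_j/4-d(\cdot,z)\}_+$, $z\in Z_j$, to obtain a partition of unity $(u_{j,z})$. Let $v_{j,z}$ equal one within distance $(1+t/4)r_j$ of $z$, vanish beyond distance $(1+t/2)r_j$, and be affine in $d(\cdot,z)$ in between.

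By doubling, $Z_j$ can be colored with $m_0=m_0(K,t)$ colors so that points of the same color are more than $(4+1/t)r_j$ apart. Summing over each color class defines maps $u_j,v_j:X\to[0,1]^{m_0}$. The entries of $u_j$ sum to one.

Fix $x\ne y$ and write $d=d(x,y)$. The number $u_j(x)^\top v_j(y)$ lies in $[0,1]$. It equals one if $d\le r_j$, and it equals zero if $(1+t)r_j\le d\le r_j/t$. Also $u_j(x)^\top v_j(x)=1$. Hence
\[
T_j=\tfrac12\{u_j(x)-u_j(y)\}^\top\{v_j(x)-v_j(y)\}
\]
lies in $[0,1]$, vanishes when $r_j\ge d$, and equals one when $td\le r_j\le d/(1+t)$. Since $tr_j=r_{j+1}-r_j$, we obtain
\begin{equation}\label{eq:sum}
\Bigl|\sum_jtr_jT_j-d\Bigr|\le2td.
\end{equation}

By doubling again, the increments of $u_j$ and $v_j$ between $x$ and $y$ have norm at most $C_0\min(1,d/r_j)$, where $C_0=C_0(K,t)$. Fix a base point $x_0$ and a positive integer $L$. For $a\in[L]$, define the absolutely convergent series
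\[
U_a(x)=\sum_{j\equiv a\ (\mathrm{mod}\ L)}\sqrt{tr_j}\,\{u_j(x)-u_j(x_0)\},
\]
and define $V_a$ from the $v_j$ in the same way. The kernel
\[
\Delta_1(x,y)=\frac12\sum_{a=1}^L\{U_a(x)-U_a(y)\}^\top\{V_a(x)-V_a(y)\}
\]
differs from $\sum_jtr_jT_j$ by at most $C_0^2\,d\sum_{|i-j|\ge L}w_iw_j$, where $w_j=\min(r_j/d,d/r_j)^{1/2}$.

The weights $w_j$ decay geometrically away from $j=\log_{1+t}d$. In each term of the last sum, one index is at least $L/2$ away from this value. So the sum tends to zero as $L\to\infty$, uniformly in $d$. By \eqref{eq:sum}, there is $L=L(K,t)$ for which $|\Delta_1-d|\le3td$ on all pairs.

The kernel $\Delta_1$ is symmetric, vanishes on the diagonal, and has rank at most $2Lm_0+2$. Its pointwise square therefore has rank at most $m=(2Lm_0+2)^2$. By Lemma~\ref{lem:mds}, that square is realized in $\R^{m,m}$. Rescale, and choose $t<1/3$ with $(1+3t)/(1-3t)\le1+\eps$.
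\end{proof}

\section*{References}
\begingroup\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Assouad, P. (1983). Plongements lipschitziens dans $\R^n$. \emph{Bull. Soc. Math. France} 111, 429--448.
\item Bartal, Y., N. Linial, M. Mendel and A. Naor (2005). On metric Ramsey-type phenomena. \emph{Ann. of Math.} 162, 643--709.
\item Conti, S., C. De Lellis and L. Sz\'ekelyhidi, Jr. (2012). $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In \emph{Nonlinear Partial Differential Equations}, Abel Symposia 7, 83--116.
\item Goldfarb, L. (1985). A new approach to pattern recognition. In \emph{Progress in Pattern Recognition 2}. North-Holland.
\item Gromov, M. (1986). \emph{Partial Differential Relations}. Springer.
\item Gupta, A., R. Krauthgamer and J. R. Lee (2003). Bounded geometries, fractals, and low-distortion embeddings. In \emph{Proc. 44th FOCS}, 534--543.
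\item Har-Peled, S. and M. Mendel (2006). Fast construction of nets in low-dimensional metrics and their applications. \emph{SIAM J. Comput.} 35, 1148--1184.
\item Heinonen, J. (2003). \emph{Geometric Embeddings of Metric Spaces}. Report 90, University of Jyv\"askyl\"a.
\item Kahane, J.-P. (1981). H\'elices et quasi-h\'elices. In \emph{Mathematical Analysis and Applications, Part B}. Academic Press.
\item Kuiper, N. H. (1955). On $C^1$-isometric imbeddings I, II. \emph{Indag. Math.} 17, 545--556, 683--689.
\item Laakso, T. J. (2002). Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$. \emph{Bull. London Math. Soc.} 34, 667--676.
\item Lang, U. and C. Plaut (2001). Bilipschitz embeddings of metric spaces into space forms. \emph{Geom. Dedicata} 87, 285--307.
\item Linial, N., E. London and Y. Rabinovich (1995). The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica} 15, 215--245.
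\item Lubotzky, A., R. Phillips and P. Sarnak (1988). Ramanujan graphs. \emph{Combinatorica} 8, 261--277.
\item Minemyer, B. (2021). The isometric embedding problem for length metric spaces. \emph{J. Topol. Anal.} 13.
\item Muravya, N., A. Bespalov and A. Vozianova (2026). Dimension thresholds for relative-error representations of finite metrics in pseudo-Euclidean spaces. arXiv:2610.24254.
\item Naor, A. and O. Neiman (2012). Assouad's theorem with dimension independent of the snowflaking. \emph{Rev. Mat. Iberoam.} 28, 1123--1142.
\item Naor, A. and K. Ren (2026). A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079.
\item Nash, J. (1954). $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60, 383--396.
\item OpenAI (2026). A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding. Preprint, github.com/openai/math.
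\item Pansu, P. (1989). M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un. \emph{Ann. of Math.} 129, 1--60.
\item P\k{e}kalska, E. and R. P. W. Duin (2005). \emph{The Dissimilarity Representation for Pattern Recognition}. World Scientific.
\item Ryoo, S.-Y. (2026). Improved Assouad embeddings for doubling subsets of Hilbert space. arXiv:2612.44237.
\item Semmes, S. (1996). On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights. \emph{Rev. Mat. Iberoam.} 12, 337--410.
\item Tao, T. (2021). Embedding the Heisenberg group into a bounded-dimensional Euclidean space with optimal distortion. \emph{Rev. Mat. Iberoam.} 37, 1--44.
\item Torgerson, W. S. (1952). Multidimensional scaling: I. Theory and method. \emph{Psychometrika} 17, 401--419.
\end{list}
\endgroup

\end{document}
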